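\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fv}{\mathfrak v}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
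\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\codim}{codim}

\title[Invariant measures for H\"older actions]{Invariant measures for H\"older actions of higher-rank lattices on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study actions by homeomorphisms of a lattice in a simple Lie group $G$ on a compact manifold $M$. If the homeomorphisms are H\"older continuous, with any positive exponent, and $3\dim M$ is less than the real rank of $G$, we show that every nonempty closed invariant set carries an invariant probability measure. For cocompact lattices in $\SL(n,\R)$ acting by arbitrary homeomorphisms, we show that such a set can factor continuously onto a flag variety only if $\dim M\ge n-1$.
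\end{abstract}
\maketitle

\section{Introduction and statement of results}

Let $\Gamma$ be a lattice in a higher-rank simple Lie group $G$. Brown, Rodriguez Hertz and Wang \cite[Theorem 1.6]{BRHW} proved that an action of $\Gamma$ by $C^{1+\text{H\"older}}$ diffeomorphisms of a compact manifold $M$ has an invariant probability measure when $\dim M<r(G)$. Here $r(G)$ is the minimal resonant codimension. For the classical restricted root systems it lies between the real rank of $G$ and twice the real rank.

Our main result, Theorem \ref{thm:main}, removes a full derivative from the hypothesis. It applies to actions by H\"older homeomorphisms of arbitrarily small exponent, and to all lattices, uniform or not. The price is a constant factor in the dimension: we need $\dim M$ to be less than a third of the rank. Our second result, Theorem \ref{thm:factor}, concerns projective factors. It assumes no regularity, and its dimension bound is optimal.

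The proof in \cite{BRHW} bounds $\dim M$ from below by counting Lyapunov exponents, which a H\"older action does not have. We use the topology of the space of pairs of distinct points of $M$ instead. Assuming there is no invariant measure, we build a finite family of points indexed by the leaves of a product of $\dim M+1$ binary trees of depth $L$. Two such points are pulled apart by elements of $\Gamma$ located where their branches separate. Each tree has $2^L$ leaves, while the relevant pieces of orbits fall into only $2^{o(L)}$ types. Linear algebra modulo $2$ then produces a chain that violates the Borsuk--Ulam theorem.

\subsection{Setting and earlier work}
Throughout, $G$ is a connected almost-simple real Lie group with finite center and real rank $k\ge2$, and $\Gamma\subset G$ is a lattice. We let $M$ be a closed Riemannian manifold of diameter at most $1$, and $\alpha\colon\Gamma\to\mathrm{Homeo}(M)$ a left action, written $\gamma x=\alpha(\gamma)(x)$. The action is \emph{H\"older} if for each $\gamma$ there are $C,\theta>0$ with $\dist(\gamma x,\gamma x')\le C\dist(x,x')^\theta$ for all $x,x'$. Examples are actions by quasiconformal homeomorphisms, by homeomorphisms of class $W^{1,p}$ with $p>\dim M$, and by subanalytic homeomorphisms.

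For differentiable actions, the theorem of \cite{BRHW} has been strengthened in several ways. Brown, Fisher and Hurtado \cite{BFH1,BFH2} obtain an invariant Riemannian metric when $\dim M<r(G)$. An, Brown and Zhang \cite{ABZ} reach the optimal dimension for many non-split groups. For $C^1$ actions with $\dim M<k$, invariant measures and more are obtained by Brown, Damjanovi\'c and Zhang \cite{BDZ}; see also \cite{BFH2}. All of these proofs use the derivative cocycle.

For actions by homeomorphisms, the closest published result is that of Ghys \cite{Gh}: every action of $\Gamma$ on the circle has a finite orbit. See also \cite{BM} and the finiteness theorem of Deroin and Hurtado \cite{DH}. In higher dimensions, results such as \cite{BV,Ye} treat $\SL(n,\Z)$ on manifolds with restricted topology. They rest on finite subgroups, and so do not apply to torsion-free lattices.

Several ingredients of our proof have earlier sources. Measures on the suspension that are invariant under a parabolic subgroup are the starting point of \cite{NZ,BRHW}. Obstructions on the space of pairs of distinct points go back to van Kampen, and were applied to proper actions of groups in \cite{BKK,BF}. The obstruction we use is a chain-level form of the Conner--Floyd version of the Borsuk--Ulam theorem \cite{CF}. Averages of unipotent coboundaries along a diagonal flow are studied in \cite{CE,Shi}, and Lemma \ref{lem:martingale} is a variant of those arguments.

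\subsection{Facts about parabolic subalgebras}
See \cite{BT} for the following. Let $\fg$ be the Lie algebra of $G$, let $\fa\subset\fg$ be a maximal split torus with restricted roots $\Sigma$ and root spaces $\fg^\beta$, and let $\fg^0$ be the centralizer of $\fa$. The parabolic subalgebras containing $\fa$ are
\[
\fq(\lambda)=\fg^0\oplus\bigoplus_{\beta(\lambda)\ge0}\fg^\beta,\qquad\lambda\in\fa .
\]
A subalgebra containing a parabolic subalgebra is parabolic. The nilradical of a parabolic $\fq$ is its orthogonal $\fq^\perp$ for the Killing form. Any two parabolic subalgebras contain a common maximal split torus of $\fg$. A split torus $\fc$ in a parabolic $\fq$ lies in a maximal split torus of $\fg$ contained in $\fq$, and two maximal split tori containing $\fc$ are conjugate under the centralizer of $\fc$. The analytic subgroup of a minimal parabolic subalgebra is amenable.

\subsection{Statement of results}

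\subsubsection{Invariant measures}
\begin{theorem}\label{thm:main}
Suppose that $3\dim M<k$, or that $\Sigma$ is of type $A_k$ and $3\dim M\le k$. Then for every H\"older action of $\Gamma$ on $M$, every nonempty closed invariant subset $X\subset M$ carries a $\Gamma$-invariant Borel probability measure.
\end{theorem}

The theorem extends to compact manifolds with boundary by doubling.

\begin{corollary}
Every H\"older action of a lattice in $\SL(n,\R)$, $n\ge3$, on a compact manifold of dimension less than $n/3$ preserves a Borel probability measure.
\end{corollary}

This includes all finite-index subgroups of $\SL(n,\Z)$. The action on $\R P^{n-1}$ shows that the bound cannot grow faster than linearly in $n$.

\subsubsection{Continuous projective factors}
\begin{theorem}\label{thm:factor}
Let $\Gamma$ be a cocompact lattice in $G=\SL(n,\R)$, $n\ge3$, acting on $M$ by homeomorphisms. Suppose that some nonempty closed invariant subset $X\subset M$ admits a continuous equivariant map to $G/Q$, where $Q$ is a proper parabolic subgroup. Then $\dim M\ge n-1$.
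\end{theorem}

Equality holds for $M=\R P^{n-1}$.

Theorem \ref{thm:main} does not contain the theorem of \cite{BRHW}, since its range of dimensions is smaller. We have not been able to settle the natural common strengthening.

\begin{question}
Does the conclusion of Theorem \ref{thm:main} hold for all actions by homeomorphisms when $\dim M<r(G)$, or at least when $\dim M<k$?
\end{question}

\subsection{Conventions}
We write
\[
d=\dim M,\qquad m=d+1 .
\]
Theorem \ref{thm:main} is trivial for $d=0$. If $d=1$, then by \cite{Gh} a finite-index subgroup preserves the orientation of each circle in $M$ and fixes a point on it. On a circle meeting $X$, it also fixes the first point of $X$ at or after that point. So $X$ contains a finite orbit. In the proof of Theorem \ref{thm:main} we therefore assume $d\ge2$. The letters $c,C$ denote positive constants that may change from line to line.

\section{The suspension and estimates on its base}

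\subsection{The suspension}
Let $X^\alpha$ be the quotient of $G\times X$ by the relation $(g,x)\sim(g\gamma^{-1},\gamma x)$. The group $G$ acts by $h[g,x]=[hg,x]$, and the projection $\pi\colon X^\alpha\to G/\Gamma$ is proper. Let $\nu$ be the Haar probability measure on $G/\Gamma$. The set $\cM$ of probability measures on $X^\alpha$ projecting to $\nu$ is nonempty, convex, weak-$*$ compact and $G$-invariant. If $G$ fixes a point of $\cM$, then $X$ carries a $\Gamma$-invariant probability measure \cite[Lemma 6.1]{NZ}.

Fix a right-invariant Riemannian metric on $G$ and a word length $|\cdot|$ on $\Gamma$. Put $\hgt(g\Gamma)=\dist(g,\Gamma)$, and choose for each $g$ an element $\gamma(g)\in\Gamma$ nearest to $g$. By \cite{LMR}, $|\gamma|\le C(1+\dist(\gamma,e))$. Hence
\begin{equation}\label{eq:word}
|\gamma(hg)\gamma(g)^{-1}|\le C\bigl(1+\hgt(g\Gamma)+\dist(h,e)\bigr).
\end{equation}

Let $\cC$ be the space of continuous functions on $X^\alpha$ that are constant outside a compact set. They are uniformly continuous under left translation. Since $[g,x]=[g\gamma(g)^{-1},\gamma(g)x]$, for $f\in\cC$ and $\eps>0$ there is $\delta>0$ such that, for all $g,x,x'$,
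\begin{equation}\label{eq:fiber}
\dist(\gamma(g)x,\gamma(g)x')<\delta\quad\Longrightarrow\quad|f[g,x]-f[g,x']|<\eps .
\end{equation}

We use two standard estimates; see \cite[\S\S3, 5]{KM}. First, $\nu\{\hgt>\ell\}\le Ce^{-c\ell}$. Second, for smooth $\psi,\psi'$ on $G/\Gamma$ of mean zero and $b\in\fa$,
\begin{equation}\label{eq:mixing}
|\langle\psi\circ\exp b,\psi'\rangle|\le Ce^{-c|b|}\,\|\psi\|_{\rm Sob}\|\psi'\|_{\rm Sob}.
\end{equation}
Here $\|\cdot\|_{\rm Sob}$ is an $L^2$ Sobolev norm of fixed order for the left action of $G$.

\subsection{Repeated visits to a small set}
Give $\fg$ the sup norm in a basis of weight vectors for $\fa$, and let $B_r=\exp\{Y:|Y|<r\}$. For small $r$, the set $B_r$ is symmetric and $B_rB_r\subset B_{3r}$. The next lemma is an analogue of the usual estimate for random walks on expanders.

\begin{lemma}\label{lem:visits}
There are $c,C>0$ such that for all small $r$, all Borel sets $E\subset G/\Gamma$, and all $b_1,\dots,b_n$ in a common closed Weyl chamber of $\fa$,
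\[
\nu\{z:\exp(b_1+\dots+b_j)z\in E\text{ for }0\le j\le n\}\le\prod_{j=1}^nC\bigl(\nu(B_rE)+r^{-C}e^{-c|b_j|}\bigr).
\]
\end{lemma}

\begin{proof}
Let $\omega$ be the left side, and put $a_j=\exp b_j$, $E'=B_rE$ and $V=\vol B_r$. For $a=\exp b$ let $J(a)=\exp\sum_{\beta(b)>0}\beta(b)\dim\fg^\beta$. Then $J(a_1\cdots a_n)=\prod J(a_j)$. The matrix exponential is injective on matrices with small eigenvalues, so $B_r\cap a^{-1}B_ra$ is the image under $\exp$ of $\{Y:|Y|<r,\ |\Ad(a)Y|<r\}$. Thus, uniformly in $r$ and $a$,
\begin{equation}\label{eq:bowen}
\vol(B_r\cap a^{-1}B_ra)\asymp V/J(a).
\end{equation}

Choose a smooth probability density $\phi$ supported in $B_{4r}$, with $\phi\ge c/V$ on $B_{3r}$, whose derivatives of bounded order are $O(r^{-C})$. Let $\rho_j$ be the density of $h'a_jh^{-1}$, where $h,h'$ are independent with density $\phi$. Put $T_j\psi(z)=\int\psi(gz)\rho_j(g)\,dg$. By \eqref{eq:mixing}, $T_j$ has norm at most $r^{-C}e^{-c|b_j|}$ on $L^2$ functions of mean zero. Hence $1_{E'}T_j1_{E'}$ has norm at most $\nu(E')+r^{-C}e^{-c|b_j|}$, and
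\[
I:=\int\nu\{z:g_j\cdots g_1z\in E'\text{ for }0\le j\le n\}\prod_j\rho_j(g_j)\,dg_j
\le\prod_j\bigl(\nu(E')+r^{-C}e^{-c|b_j|}\bigr).
\]
It remains to show $I\ge c^n\omega$.

Let $W\subset G^n$ consist of the tuples $g_j=h_ja_jh_{j-1}^{-1}$ with $h_0,\dots,h_n\in B_r$. For such a tuple, the set in the integrand contains the translate by $h_0$ of the set in the lemma, so has measure at least $\omega$. In the formula $\rho_j(g_j)=\int\phi(g_jha_j^{-1})\phi(h)\,dh$, restrict to $h\in h_{j-1}(B_r\cap a_j^{-1}B_ra_j)$. By \eqref{eq:bowen} this gives $\rho_j(g_j)\ge c/(VJ(a_j))$.

Finally, the bijection $(h_0,\dots,h_n)\mapsto(h_0,g_1,\dots,g_n)$ of $G^{n+1}$ preserves Haar measure. If two tuples $(h_j),(h_j')$ in $B_r^{n+1}$ give the same $(g_j)$, then $h_0^{-1}h_0'\in B_{3r}\cap a^{-1}B_{3r}a$, where $a=a_1\cdots a_n$. Therefore $V^{n+1}\le C\vol(W)V/J(a)$. These three estimates give $I\ge c^n\omega$.
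\end{proof}

Given a nonzero $b_0\in\fa$, a number $\eta_0\in(0,1)$, an open set $\Omega\subset G/\Gamma$ and an integer $\ell\ge1$, call $z\in G/\Gamma$ \emph{bad} if $\hgt(z)>\ell$, or if $\exp(ib_0)z\notin\Omega$ for more than $\eta_0\ell$ of the integers $0\le i<\ell$.

\begin{lemma}\label{lem:base}
Given $b_0$ and $\eta_0$, there is $\eps>0$ with the following property. If $\nu(\Omega)>1-\eps$, then there are $c,R>0$ such that, for all large $\ell$ and all $b_1,\dots,b_n$ of norm at least $R\ell$ in a common closed Weyl chamber,
\[
\nu\{z:\exp(b_1+\dots+b_j)z\text{ is bad for }0\le j\le n\}\le e^{-cn\ell}.
\]
\end{lemma}

\begin{proof}
With $c,C$ as in Lemma \ref{lem:visits}, choose $\eps$ with $(2C\eps)^{\eta_0}\le1/4$. Choose a compact $\Omega_0\subset\Omega$ with $\nu(\Omega_0)>1-\eps$, and a small $r$ with $B_rB_r\Omega_0\subset\Omega$. The complement $E$ of $B_r\Omega_0$ satisfies $\nu(B_rE)<\eps$. Fix an integer $T$ with $r^{-C}e^{-cT|b_0|}\le\eps$.

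If $\exp(ib_0)z\in E$ for more than $\eta_0\ell$ of the integers $0\le i<\ell$, then at least $\eta_0\ell/T$ of these lie in one residue class modulo $T$. By Lemma \ref{lem:visits}, the set of such $z$ has measure at most
\[
T\,2^{\ell/T+1}(2C\eps)^{\eta_0\ell/T-1}=O(2^{-\ell/T}).
\]
Its union $E_\ell$ with $\{\hgt>\ell-1\}$ thus has exponentially small measure.

Put $r_\ell=e^{-C'\ell}$, with $C'$ so large that $\exp(ib_0)B_{r_\ell}\exp(-ib_0)\subset B_r$ for $0\le i<\ell$. If $\ell$ is large and $z$ is bad, then $B_{r_\ell}z\subset E_\ell$. Now apply Lemma \ref{lem:visits} to the set of bad points, with radius $r_\ell$ and with $R$ large.
\end{proof}

\section{Subalgebras that preserve no measure}

In this section and the next, $G$ and $d\ge2$ satisfy the hypothesis of Theorem \ref{thm:main}, and we assume that $X$ carries no invariant probability measure. The H\"older hypothesis is not used until Section \ref{sec:main}.

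\subsection{Admissible subalgebras}
\begin{definition}
A subalgebra of $\fg$ is \emph{admissible} if its analytic subgroup fixes a point of $\cM$.
\end{definition}

Conjugates and subalgebras of admissible subalgebras are admissible. Minimal parabolic subalgebras are admissible by amenability, and $\fg$ is not.

For a parabolic $\fq\supset\fa$ and a subspace $\fc\subset\fa$, let $\fv(\fq,\fc)$ be the subalgebra generated by the root spaces $\fg^\beta\subset\fq$ with $\beta|_\fc\ne0$.

\begin{lemma}\label{lem:join}
The subalgebra $\fv=\fv(\fq,\fc)$ is an ideal of $\fq$. Let $g\in G$, and let $\fh$ be generated by $\fv$ and $\Ad(g)\fv$. If $\fh$ is admissible, then it is contained in an admissible parabolic subalgebra.
\end{lemma}

\begin{proof}
Use subscripts for the weight spaces of $\fc$. The subalgebra $\fv$ is generated by the $\fq_\chi$ with $\chi\ne0$, and is normalized by $\fq_0$. So it is an ideal of $\fq$, and its normalizer $\hat\fq$ is parabolic.

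For $\chi\neq0$ we have $\fv_{\pm\chi}=\fq_{\pm\chi}$, and hence $(\fv^\perp)_\chi=(\fq^\perp)_\chi\subset\fv$. Also $[(\fv^\perp)_0,\fv_\chi]\subset(\fv^\perp)_\chi\subset\fv$. Thus $\fv^\perp\subset\hat\fq$, that is, $\hat\fq^\perp\subset\fv$. It follows that $\fh$ is normalized by
\[
\hat\fq^\perp+(\hat\fq\cap\Ad(g)\hat\fq).
\]
Relative to a common maximal split torus, write $\hat\fq=\fq(\lambda)$ and $\Ad(g)\hat\fq=\fq(\lambda')$. The displayed space contains $\fq(\lambda+\eps\lambda')$ for small $\eps>0$. So a minimal parabolic subalgebra $\fp$ normalizes $\fh$. Its analytic subgroup acts on the nonempty compact convex set of $\fh$-invariant measures in $\cM$, and has a fixed point there. Hence $\fh+\fp$ is admissible.
\end{proof}

\subsection{A choice of commuting root groups}
We will use the following observation twice.
\begin{itemize}
\item[$(*)$] Suppose the roots $e_i-e_j$ of a system of type $A_n$ do not all vanish at $\lambda$. Then there are $n$ linearly independent roots that are negative at $\lambda$, no two of which add up to a root.
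\end{itemize}
Indeed, split the indices into nonempty sets $I,I'$ with $(e_i-e_j)(\lambda)<0$ for all $i\in I$ and $j\in I'$. These roots span, and we choose a basis among them.

\begin{proposition}\label{prop:roots}
There are an admissible parabolic $\fq\supset\fa$, linearly independent roots $\beta_1,\dots,\beta_m$, and commuting vectors $Y_j\in\fg^{\beta_j}$ with the following property. Put
\[
\fb=\bigcap_j\ker\beta_j,\qquad u(y)=\exp\sum_jy_jY_j\quad(y\in\R^m).
\]
For every $y\ne0$ and every subspace $\fc\subset\fb$ of codimension less than $d$, the subalgebra generated by $\fv(\fq,\fc)$ and $\Ad(u(y))^{-1}\fv(\fq,\fc)$ is not admissible.
\end{proposition}

\begin{proof}
Either $\Sigma$ is of type $A_k$ with $k\ge3d$, or $k\ge3d+1\ge7$ and $\Sigma$ is of type $B_k$, $C_k$, $BC_k$, $D_k$, $E_7$ or $E_8$. In type $A_k$, number the simple roots $\alpha_1,\dots,\alpha_k$ along the diagram. Otherwise, number them so that $\alpha_1,\dots,\alpha_{k-1}$ is a chain of type $A$, and the neighbor of $\alpha_k$ has index at least $k-3$. Note that then $k-3\ge m+1$.

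Choose $\mathfrak{sl}_2$-triples for $\alpha_1,\dots,\alpha_{3d}$. By the Serre relations they generate a subalgebra $\fs\cong\mathfrak{sl}(3d+1,\R)$. Its diagonal lies in $\fa$, and its matrix units $E_{ij}$ lie in root spaces $\fg^{e_i-e_j}$, which are positive for $i<j$. Let $\fl\cong\mathfrak{sl}(d+2,\R)$ be the upper left block, with simple roots $\alpha_1,\dots,\alpha_m$.

\smallskip
\emph{Case 1: no admissible parabolic subalgebra contains $\fl$.}
Let $\fq$ be the standard minimal parabolic subalgebra, and let $Y_j=E_{2d+j,1}$ for $1\le j\le m$. The $2d-1$ roots $e_1-e_i$, $2\le i\le2d$, are linearly independent on $\fb$. So at most $d-1$ of them vanish on $\fc$. Choose a set $I$ of $d$ indices $i$ for which they do not. Then $\fv(\fq,\fc)$ contains $E_{1i}$ and $E_{ij}$ for all $i\in I$ and $j>2d$.

Write $\xi_i$ for the standard basis of $\R^{3d+1}$, so that $E_{ij}=\xi_i\otimes\xi_j^*$. Put $w=\sum y_j\xi_{2d+j}$, and fix $j>2d$ with $w_j=\xi_j^*(w)\ne0$. Then
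\[
\Ad(u(y))^{-1}E_{1i}=E_{1i}-w\otimes\xi_i^*,\qquad
\Ad(u(y))^{-1}E_{ij}=E_{ij}+w_jE_{i1}.
\]
So the subalgebra in the proposition contains $E_{1i}$, $E_{i1}$, $w\otimes\xi_i^*$ and $E_{ij}$ for $i\in I$. The $d+2$ vectors $\xi_1,w,\xi_i$ ($i\in I$) are dual to the covectors $\xi_1^*,\xi_j^*/w_j,\xi_i^*$. Hence these matrices generate a conjugate of $\fl$. By Lemma \ref{lem:join}, the subalgebra is not admissible.

\smallskip
\emph{Case 2: some admissible parabolic subalgebra contains $\fl$.}
Among these, choose $\fq$ so that the ideal $\fv$ of $\fq$ generated by $\fl$ has the largest possible dimension. Let $\fa_0$ be the span of the coroots of $\alpha_1,\dots,\alpha_d$. Since $\fl$ is simple, $\fv$ is also the ideal generated by any nonzero $b\in\fa_0$.

We may assume $\fa\subset\fq$. Indeed, after conjugating by an element that centralizes $\fa\cap\fl$, we have $\fq=\fq(\lambda)$, and still $\fa\cap\fl\subset[\fq,\fq]$. As $\lambda$ is orthogonal to $[\fq,\fq]$, the roots $\alpha_1,\dots,\alpha_m$ vanish at $\lambda$. So $\fq$ still contains $\fl$, and the dimension of the ideal generated by $b$ has not changed.

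For every nonzero $b\in\fa_0$ we now have
\begin{equation}\label{eq:v}
\fv=\fv(\fq,\R b).
\end{equation}
This is because the right side is an ideal meeting $\fl$ nontrivially, while any ideal containing $b$ contains the eigenspaces of $\ad b$ with nonzero eigenvalue.

The normalizer of $\fv$ is a parabolic subalgebra $\fq(\hat\lambda)$. It is proper, since $\fg$ is simple and $0\ne\fv\ne\fg$. It contains $\fl$, so $\alpha_i(\hat\lambda)=0$ for $i\le m$. Hence $\alpha_i(\hat\lambda)\ne0$ for some $i>m$. The roots $\alpha_{m+1},\dots,\alpha_k$ vanish on $\fa_0$ and span an irreducible root system. As $2m\le3d$, this system contains the system of type $A_m$ spanned by $\alpha_{m+1},\dots,\alpha_{2m}$. Its Weyl group acts irreducibly, so some conjugate of this $A_m$ does not vanish at $\hat\lambda$. Choose $\beta_1,\dots,\beta_m$ in that conjugate by $(*)$, and choose any nonzero $Y_j\in\fg^{\beta_j}$. The conjugate contains all roots of $\Sigma$ in its span, so the $Y_j$ commute. Moreover $\fa_0\subset\fb$.

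Let $y$ and $\fc$ be as in the statement. Since $\dim\fa_0=d$, there is a nonzero $b\in\fc\cap\fa_0$. By \eqref{eq:v}, $\fv\subset\fv(\fq,\fc)$. So it suffices to show that the subalgebra $\fh$ generated by $\fv$ and $\Ad(u(y))^{-1}\fv$ is not admissible.

Suppose it is. By Lemma \ref{lem:join}, it lies in an admissible parabolic $\fq'$. Since $u(y)$ centralizes $b$, the algebra $\fh$ is generated by eigenvectors of $\ad b$ with nonzero eigenvalue. It therefore lies in the ideal of $\fq'$ generated by $\fl$. Maximality gives $\fh=\fv$. Thus the unipotent map $\Ad(u(y))$ preserves $\fv$, and so does its logarithm. This says $\sum y_jY_j\in\fq(\hat\lambda)$, contrary to $\beta_j(\hat\lambda)<0$.
\end{proof}

\section{Coboundaries and separation of orbits}

Fix the data of Proposition \ref{prop:roots}, and a measure $\mu\in\cM$ invariant under the analytic subgroup of $\fq$. Identify $\fb$ isometrically with $\R^{k-m}$, and note that $k-m\ge2d-1\ge d+1$. Fix $b_0\in\fb$ such that $\beta(b_0)\ne0$ for every root $\beta$ with $\beta|_\fb\ne0$. Put
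\[
\cS=\{y\in\R^m:\tfrac12\le|y|_\infty\le\tfrac32\}.
\]

\subsection{Tests}
A \emph{test with root $\beta$} is a function $F=f\circ\exp Y-f$, where $f\in\cC$, $Y\in\fg^\beta\subset\fq$ and $\beta|_\fb\ne0$.

\begin{lemma}\label{lem:tests}
There is $C_0>0$ such that for every $\eps>0$ there are a finite set $\cT$ of tests, an integer $N_0$, and an open set $\Omega\subset G/\Gamma$ with $\nu(\Omega)>1-\eps$, with the following property. Let $y\in\cS$, and let $\fc\subset\fb$ be a subspace of codimension less than $d$ cut out by roots. Then there are sums $\Phi,\Phi'$ of tests in $\cT$ whose roots do not vanish on $\fc$, with at most $N_0$ terms in all, such that
\[
\Phi+\Phi'\circ u(y)\ge1\ \text{ on }\pi^{-1}\Omega,\qquad
\Phi+\Phi'\circ u(y)\ge-C_0\ \text{ on }X^\alpha .
\]
\end{lemma}

\begin{proof}
Fix $y$ and $\fc$. Consider the linear space of functions
\[
\Phi+\Phi'\circ u(y)+\psi\circ\pi .
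\]
Here $\Phi,\Phi'$ are sums of tests whose roots do not vanish on $\fc$, and $\psi$ is continuous on $G/\Gamma$, of mean zero, and constant outside a compact set. We regard these as functions on $X^\alpha$ if it is compact, and on its one-point compactification otherwise. A probability measure annihilating them would belong to $\cM$, and would be invariant under $\fv(\fq,\fc)$ and $\Ad(u(y))^{-1}\fv(\fq,\fc)$. By Proposition \ref{prop:roots} there is no such measure. By the Hahn--Banach theorem, one of these functions is at least $3$ everywhere.

The same $\Phi,\Phi',\psi$ give a function at least $2$ for all nearby $y$. Since $\cS$ is compact and there are finitely many $\fc$, finitely many triples suffice. Let $C_0$ bound their functions $|\psi|$.

Now let $\eps$ be given. For each triple choose a nonzero $Y\in\fg^\beta\subset\fq$ with $\beta|_\fc\ne0$, and put $\psi_n=\frac1n\sum_{0\le i<n}\psi\circ\exp(iY)$. Then $(\psi-\psi_n)\circ\pi$ is a test with root $\beta$. After adding it to $\Phi$, we have $\Phi+\Phi'\circ u(y)\ge2-\psi_n\circ\pi$. By Moore's ergodicity theorem, $\psi_n\to0$ in measure. Take $n$ large, and let $\Omega$ be the set where all the $\psi_n$ are less than $1$.
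\end{proof}

Put $\eta_0=1/(4+4C_0)$. Take $\eps$ from Lemma \ref{lem:base}, and then $\cT,N_0,\Omega$ from Lemma \ref{lem:tests}. This fixes the meaning of \emph{bad} for each $\ell$. Put $\eta=1/(4N_0)$, and say that $F\in\cT$ \emph{fails} at $p\in X^\alpha$ if
\[
\frac1\ell\sum_{i=0}^{\ell-1}F(\exp(ib_0)p)>\eta .
\]

\begin{lemma}\label{lem:sep}
There is $\delta_0>0$, independent of $\ell$, with the following property. Let $y\in\cS$ and $x,x'\in X$, and suppose that $g\Gamma$ is not bad. Suppose the roots of the tests that fail at $[g,x]$ or at $[u(y)g,x']$ span a subspace of $\fb^*$ of dimension less than $d$. Then for some $0\le i<\ell$, the element $\gamma^*=\gamma(\exp(ib_0)u(y)g)$ satisfies $\dist(\gamma^*x,\gamma^*x')\ge\delta_0$.
\end{lemma}

\begin{proof}
Let $\fc\subset\fb$ be the common kernel of these roots, and take $\Phi,\Phi'$ from Lemma \ref{lem:tests}. None of their terms fails at either point. Write $g_i=\exp(ib_0)g$, and recall that $u(y)$ commutes with $\exp(ib_0)$. The average over $0\le i<\ell$ of $\Phi[g_i,x]+\Phi'[u(y)g_i,x']$ is then at most $N_0\eta=1/4$. The average of $\Phi[g_i,x]+\Phi'[u(y)g_i,x]$ is at least $1-\eta_0-\eta_0C_0=3/4$. So for some $i$ the two values of $\Phi'$ differ by at least $1/2$. There are finitely many possible $\Phi'$, and \eqref{eq:fiber} applies.
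\end{proof}

\subsection{Where the tests fail}
\begin{lemma}\label{lem:martingale}
Let $F\in\cT$ have root $\beta$. There is $c>0$ such that for all large $\ell$, and all $b_1,\dots,b_n\in\fb$ whose values $\beta(b_j)$ are pairwise at least $\ell|\beta(b_0)|$ apart,
\[
\mu\{p:F\text{ fails at }\exp(b_j)p\text{ for all }j\}\le e^{-cn\ell}.
\]
\end{lemma}

\begin{proof}
Write $F=f\circ\exp Y-f$ and $\rho=|\beta(b_0)|$. Since $\mu$ is invariant under $\exp(\R Y)$, it suffices to prove the bound for the random point $\exp(tY)p$, uniformly in $p$, where $t$ is uniform in a sufficiently long dyadic interval.

Consider the $n\ell$ elements $b=b_j+ib_0$ with $0\le i<\ell$. Their values $\beta(b)$ are pairwise at least $\rho$ apart. Put $\lambda_b=e^{\beta(b)}$ and
\[
\phi_b(t)=F(\exp(b)\exp(tY)p)=F(\exp(\lambda_btY)\exp(b)p).
\]
By uniform continuity there is $\zeta>0$, depending only on $F$ and $\eta$, such that $\phi_b$ varies by at most $\eta/4$ on intervals of length $\zeta/\lambda_b$. Since $F$ is a coboundary, the integral of $\phi_b$ over any interval is at most $2\|f\|_\infty/\lambda_b$.

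Choose an integer $T$ with $4\|f\|_\infty e^{-T\rho}/\zeta\le\eta/4$. List the elements $b$ by increasing $\beta(b)$, and split the list into residue classes modulo $T$. If $F$ fails at all $n$ points, then the average of the $\phi_b(t)$ over some class exceeds $\eta$.

Fix a class, and renumber its functions $\phi_1,\phi_2,\dots$, with rates $\lambda_1<\lambda_2<\cdots$. Let $\mathcal D_i$ be the partition into dyadic intervals of length in $(\zeta/2\lambda_i,\zeta/\lambda_i]$, and let $\mathcal D_0$ be trivial. Then
\[
\phi_i\le\mathbb E(\phi_i\mid\mathcal D_i)+\eta/4,\qquad
\mathbb E(\phi_i\mid\mathcal D_{i-1})\le\eta/4 .
\]
So if the $\phi_i$ have average above $\eta$, the bounded martingale differences $\mathbb E(\phi_i\mid\mathcal D_i)-\mathbb E(\phi_i\mid\mathcal D_{i-1})$ have average above $\eta/2$. By Azuma's inequality this has probability at most $e^{-c\lfloor n\ell/T\rfloor}$. Sum over the $T$ classes.
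\end{proof}

Let $\Lambda_D=\{0,\dots,D\}^{k-m}\subset\fb$. Given $R,N,D,\ell$, call $p\in X^\alpha$ \emph{regular} if the following hold.
\begin{enumerate}
\item For each $F\in\cT$, with root $\beta$, the set of $t\in\Lambda_D$ such that $F$ fails at $\exp(\ell t)p$ lies within distance $R$ of a union of at most $N$ hyperplanes of $\fb$. These hyperplanes are parallel to $\fb\cap\ker\beta$ and pass through points of $\Lambda_D$.
\item The set of $t\in\Lambda_D$ such that $\exp(\ell t)\pi(p)$ is bad lies within distance $R$ of a set of at most $N$ points of $\Lambda_D$.
\end{enumerate}
It is essential in the next lemma that $N$ does not depend on $D$.

\begin{lemma}\label{lem:regular}
There is $R$ such that for every $\kappa>0$ there is $N$ with the following property. For every $D$ and all sufficiently large $\ell$, the regular points have $\mu$-measure at least $1-e^{-\kappa\ell}$.
\end{lemma}

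\begin{proof}
Take $R$ at least as large as in Lemma \ref{lem:base}, and at least $|b_0|$. Choose $n$ with $cn>\kappa$ for each of the constants $c$ in Lemmas \ref{lem:base} and \ref{lem:martingale}. Let $N\ge n$.

Suppose (1) is false for $F$. A maximal set of failing $t$ whose values $\beta(t)$ are $|\beta(b_0)|$-separated then has at least $n$ elements. By Lemma \ref{lem:martingale}, this has probability at most $|\Lambda_D|^ne^{-cn\ell}$.

Suppose (2) is false. Then there is an $R$-separated set of more than $N$ elements $t$ giving bad points. Order it, and color each pair by a closed Weyl chamber containing its difference. If $N$ is large in terms of $n$, Ramsey's theorem gives $t_0,\dots,t_n$ whose consecutive differences lie in one chamber. By Lemma \ref{lem:base}, this has probability at most $|\Lambda_D|^{n+1}e^{-cn\ell}$.

The sum of these bounds is less than $e^{-\kappa\ell}$ for large $\ell$.
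\end{proof}

\section{Main propositions and proofs of Theorems \ref{thm:main} and \ref{thm:factor}}\label{sec:main}

The two propositions below involve no group action. They are proved in Section \ref{sec:props}.

\subsection{A Borsuk--Ulam obstruction over products of trees}
Here $d\ge1$ and $m=d+1$. Fix an integer $L\ge1$, and let $\mathcal V=(\{0,1\}^L)^m$ be the set of $m$-tuples $v=(v_1,\dots,v_m)$ of binary words of length $L$. A \emph{$j$-line} is a subset of $\mathcal V$ obtained by fixing all the words except $v_j$. A pair $(v,v')$ is \emph{transverse} if $v_j\ne v_j'$ for every $j$. We then let $n_j\in\{1,\dots,L\}$ be the first position at which $v_j$ and $v'_j$ differ.

By a \emph{cell} we mean a closed cell of the unit cubical grid in $[0,L]^m$. Let $\cK$ be a triangulation of
\[
\{q\in[0,L]^m:q_j=0\text{ for some }j\}
\]
that refines the cells. Order its vertices, and let $|\cK|$ be its number of simplices. For a transverse pair and a nonempty $J\subset\{1,\dots,m\}$, put
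\[
P_J(v,v')=\{q:0\le q_i\le n_i\text{ for all }i,\ \ q_j=0\text{ for }j\in J\}.
\]
Let $P_\emptyset(v,v')$ be the simplicial cone over $\bigcup_jP_{\{j\}}(v,v')$, with apex $*$ placed last in the order. A simplex of $P_\emptyset(v,v')$ other than $*$ is \emph{outer} if, for some $i$, all its vertices other than $*$ lie in $\{q_i=n_i\}$.

\begin{proposition}\label{prop:BU}
Let $S\subset\mathcal V$ with $|S|\ge|\mathcal V|/2$. Suppose that for each transverse pair in $S$ we are given a continuous map $f_{v,v'}\colon P_\emptyset(v,v')\to M$, and that the following hold.
\begin{enumerate}
\item[(a)] The maps $f_{v,v'}$ and $f_{v',v}$ differ at every point of every outer simplex.
\item[(b)] For each $j$ and each simplex $\sigma\subset\{q_j=0\}$ of $\cK$, there is a coloring of $S$ that uses at most $r$ colors on each $j$-line, such that $f_{v,v'}|_\sigma$, when defined, depends only on the colors of $v$ and $v'$.
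\end{enumerate}
Then $2mr|\cK|\ge2^L$.
\end{proposition}

\subsection{Avoiding subspaces by a local rule}
\begin{proposition}\label{prop:avoid}
Given $m,n,N'$, there is $\eps_0>0$ with the following property. Suppose that each $q\in\{0,\dots,L\}^m$ is assigned a family $\cF(q)$ of at most $N'$ affine subspaces of $\R^n$. Then one can choose a continuous map $\tau\colon[0,L]^m\to[0,1]^n$, affine on the simplices of the barycentric subdivision of the cells, such that for every cell $e$:
\begin{enumerate}
\item $\dist(\tau(e),\Pi)\ge\eps_0$ whenever $q$ is a vertex of $e$, $\Pi\in\cF(q)$ and $\codim\Pi>\dim e$;
\item $\tau|_e$ depends only on the families $\cF(q)$ with $q$ within sup-distance $1$ of $e$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem \ref{thm:main}}
Suppose that $X$ carries no invariant probability measure, and keep the notation of the previous two sections. We construct maps that contradict Proposition \ref{prop:BU}.

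\subsubsection*{Step 1: constants}
Choose a homomorphism $a\colon\Z^m\to\exp\fa$ with $\beta_j(\log a(q))=q_j\log3$. By \eqref{eq:word}, there is an integer $C_1$ such that
\begin{equation}\label{eq:C1}
|\gamma(hg)\gamma(g)^{-1}|\le C_1\ell
\end{equation}
whenever $\hgt(g\Gamma)\le\ell$ and $h=\exp(\ell t+ib_0)a(q)u(y)$, with $|t|_\infty\le1$, $0\le i<\ell$, $|q|_\infty\le1$ and $|y|_\infty\le3/2$.

Choose $C_2\ge1$ and $\theta\in(0,1)$ such that the generators of $\Gamma$ and their inverses are $\theta$-H\"older with constant $C_2$. By induction on word length, every $\gamma$ with $|\gamma|\le C_1\ell$ has modulus of continuity
\[
H(s)=C_2^{1/(1-\theta)}\,s^{\theta^{C_1\ell}} .
\]
Write $H^i$ for its $i$-th iterate. Fix $K>\theta^{-(m+1)C_1}$, and put
\[
\delta=\exp(-K^\ell),\qquad L=\lceil(2K)^\ell\rceil .
\]
Then $H^{m+1}(\delta)\to0$ as $\ell\to\infty$. So for large $\ell$,
\begin{equation}\label{eq:small}
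H^{m+1}(\delta)\text{ is less than }\delta_0/2\text{ and less than the convexity radius of }M .
\end{equation}
This is the only use of the H\"older hypothesis.

Fix $\kappa>m\log(2K)$, and take $R,N$ from Lemma \ref{lem:regular}. Consider $d$ hyperplanes of $\fb$ that are level sets of roots linearly independent on $\fb$. There is $R'\ge R$ such that a point within $R$ of each of them is always within $R'$ of their intersection. Take $\eps_0$ from Proposition \ref{prop:avoid}, with $n=k-m$ and $N'=2N+(2N|\cT|)^d$. Fix an integer $D>(R'+\sqrt k)/\eps_0$. Only $\ell$ remains free, and it will tend to infinity.

\subsubsection*{Step 2: the points}
For $v\in\mathcal V$ let $u_v=u(y)$, where $y_j=\sum_{i=1}^Lv_j(i)3^{-i}$. Choose $g_0\Gamma$ at random according to $\nu$. For each $v$, choose a point $p_v=[u_vg_0,x_v]$ according to the conditional measure of $\mu$ on the fiber over $u_vg_0\Gamma$. Each $p_v$ has law $\mu$, and so does each $a(q)p_v$.

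Let $S$ be the set of $v$ such that $a(q)p_v$ is regular for all $q\in\{0,\dots,L\}^m$. The expected density of $S$ in $\mathcal V$ is at least $1-(L+1)^me^{-\kappa\ell}$, which tends to $1$. Fix an outcome with $|S|\ge|\mathcal V|/2$. For $v\in S$ and each $q$, fix hyperplanes and points as in the definition of regularity of $a(q)p_v$, and call them the \emph{obstacles} of $(v,q)$. The number of possible lists of obstacles is bounded independently of $\ell$.

For $t\in\Lambda_D$, put
\[
g_v(q,t)=\exp(\ell t)\,a(q)\,u_v\,g_0 .
\]
Two ternary expansions with digits $0,1$ that first differ in position $n$ are between $\frac12 3^{-n}$ and $\frac32 3^{-n}$ apart. Hence, for a transverse pair and an integer point $q$ with $0\le q_i\le n_i$ for all $i$,
\begin{equation}\label{eq:offset}
g_{v'}(q,t)=u(y)g_v(q,t)\ \text{ with }|y|_\infty\le\tfrac32,\quad\text{and }y\in\cS\text{ if }q_i=n_i\text{ for some }i .
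\end{equation}
Likewise,
\begin{equation}\label{eq:line}
g_{v'}(q,t)=u(y)g_v(q,t)\ \text{ with }|y|_\infty\le1,\quad\text{if $v,v'$ lie on one $j$-line and }q_j=0 .
\end{equation}

\subsubsection*{Step 3: avoiding the obstacles}
Fix a transverse pair $(v,v')$ in $S$. From the obstacles of $(v,q)$ and $(v',q)$, form a family consisting of all the points, and all intersections of $d$ of the hyperplanes with linearly independent normals. The points have codimension at least $d+1$, and the intersections have codimension $d$. Let $\cF(q)$ be this family scaled by $1/D$, and take $\tau$ from Proposition \ref{prop:avoid}. The pair $(v',v)$ gives the same $\tau$.

Let $\cK$ be an iterated barycentric subdivision, so fine that each coordinate of $D\tau$ varies by at most $1$ on each simplex. The number of subdivisions needed depends only on $D$ and $m$. So one $\cK$ serves for all pairs, and $|\cK|=O(L^d)$.

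For a vertex $z\ne*$ of $P_\emptyset(v,v')$, put $q(z)=\lfloor z\rfloor$ and $t(z)=\lfloor D\tau(z)\rfloor\in\Lambda_D$, coordinatewise. Then $q(z)$ is a vertex of the smallest cell containing $z$. Put
\[
g_z=g_v(q(z),t(z)),\quad g'_z=g_{v'}(q(z),t(z)),\quad\gamma_z=\gamma(g_z),\quad\gamma'_z=\gamma(g'_z).
\]
The smallest cell containing $z$ has dimension at most $d$. So $t(z)$ is more than $R'$ away from the obstacle points, and neither $g_z\Gamma$ nor $g_z'\Gamma$ is bad. By \eqref{eq:C1}, adjacent vertices $z,\bar z$ satisfy
\begin{equation}\label{eq:adjacent}
|\gamma_z\gamma_{\bar z}^{-1}|\le C_1\ell .
\end{equation}

Suppose that $z$ belongs to an outer simplex. Then $z_j=0$ and $z_i=n_i$ for some $i\ne j$, so $z$ lies in a cell of dimension at most $d-1$. Hence $t(z)$ is also more than $R'$ away from the intersections of hyperplanes. It follows that the roots of the tests failing at $[g_z,x_v]$ or at $[g_z',x_{v'}]$ span a subspace of $\fb^*$ of dimension less than $d$. By \eqref{eq:offset}, Lemma \ref{lem:sep} and \eqref{eq:C1}, there is $\gamma^*\in\Gamma$ with
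\begin{equation}\label{eq:apart}
\dist(\gamma^*x_v,\gamma^*x_{v'})\ge\delta_0,\qquad
|\gamma^*\gamma_z^{-1}|\le C_1\ell,\qquad|\gamma^*(\gamma_z')^{-1}|\le C_1\ell .
\end{equation}

\subsubsection*{Step 4: the maps}
Fix a $\delta$-dense subset of $M$ with $O(\delta^{-d})$ points, and a map $x\mapsto\langle x\rangle$ sending each $x\in M$ to a point of this subset within $\delta$ of $x$. Define $f=f_{v,v'}$ on vertices by
\[
f(*)=x_v,\qquad f(z)=\gamma_z^{-1}\langle\gamma_zx_v\rangle .
\]
Extend it by induction on dimension. If $\sigma$ has first vertex $z$ and opposite face $\bar\sigma$, let $\gamma_z\circ f|_\sigma$ be the geodesic cone from $\langle\gamma_zx_v\rangle$ over $\gamma_z\circ f|_{\bar\sigma}$. We claim that
\begin{equation}\label{eq:ball}
\gamma_zf(\sigma)\text{ lies within }H^{\dim\sigma}(\delta)\text{ of }\gamma_zx_v .
\end{equation}
Indeed, $\gamma_zf(\bar\sigma)$ lies in this ball: trivially if $\bar\sigma=*$, and otherwise by induction and \eqref{eq:adjacent}. The ball also contains the cone point, and it is convex by \eqref{eq:small}. So the cone is well defined and satisfies \eqref{eq:ball}. The definition agrees with the earlier one on each face of $\sigma$, so $f$ is continuous.

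Let $\sigma$ be outer, with first vertex $z$, and take $\gamma^*$ from \eqref{eq:apart}. By \eqref{eq:ball} and \eqref{eq:small}, the sets $\gamma^*f_{v,v'}(\sigma)$ and $\gamma^*f_{v',v}(\sigma)$ lie in the open balls of radius $\delta_0/2$ about $\gamma^*x_v$ and $\gamma^*x_{v'}$. They are therefore disjoint. This is condition (a) of Proposition \ref{prop:BU}.

\subsubsection*{Step 5: the colors}
Let $\sigma\subset\{q_j=0\}$ be a simplex of $\cK$, and let $e\subset\{q_j=0\}$ be the smallest cell containing it. Color $v\in S$ by the following data:
\begin{itemize}
\item the obstacles of $(v,q)$, for all $q$ within sup-distance $1$ of $e$;
\item the element $\gamma=\gamma(g_v(q,t))$ and the point $\langle\gamma x_v\rangle$, for each vertex $q$ of $e$ and each $t\in\Lambda_D$ such that $g_v(q,t)\Gamma$ is not bad.
\end{itemize}
The colors of $v$ and $v'$ determine $\tau|_e$. They therefore determine $t(z)$, $\gamma_z$ and $\langle\gamma_zx_v\rangle$ at the vertices of $\sigma$, and hence $f_{v,v'}|_\sigma$.

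Let $v$ range over a $j$-line. By \eqref{eq:line} and \eqref{eq:C1}, each recorded $\gamma$ takes at most $e^{C\ell}$ values. So condition (b) holds with
\[
r\le C\bigl(e^{C\ell}\delta^{-d}\bigr)^{2^m|\Lambda_D|}=\exp\bigl(O(K^\ell)\bigr).
\]
Proposition \ref{prop:BU} now gives $L=O(K^\ell)$. This contradicts $L\ge(2K)^\ell$ for large $\ell$. \qed

\subsection{Proof of Theorem \ref{thm:factor}}
Let $\psi\colon X\to G/Q$ be the equivariant map. It is onto, because $\Gamma$ acts minimally on $G/Q$ \cite[Lemma 8.5]{Mo}. In particular $d\ge1$. Suppose that $m=d+1\le n-1$.

We may assume that $Q$ has Lie algebra $\fq(\lambda)$ with $\lambda\ne0$. By $(*)$, there are linearly independent roots $\beta_1,\dots,\beta_m$, negative at $\lambda$, with commuting nonzero root vectors $Y_j$. Define $u(y)$, $a(q)$ and $u_v$ as above, and put $g_v(q)=a(q)u_v$. Then \eqref{eq:offset} and \eqref{eq:line} hold with $t$ omitted. Take $S=\mathcal V$, and choose $x_v\in X$ with $\psi(x_v)=u_v^{-1}Q$.

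For a transverse pair, and for $q$ and $y$ as in \eqref{eq:offset},
\[
g_v(q)\psi(x_v)=Q,\qquad g_v(q)\psi(x_{v'})=u(-y)Q .
\]
For $y\in\cS$ these two points are a definite distance apart. Since $\Gamma$ is cocompact, $\gamma(g)g^{-1}$ stays in a compact subset of $G$. As $\psi$ is equivariant and uniformly continuous, there is $\delta_0>0$, independent of $L$, such that $\gamma^*=\gamma(g_v(q))$ satisfies $\dist(\gamma^*x_v,\gamma^*x_{v'})\ge\delta_0$ whenever $y\in\cS$.

Let $\cK$ be the first barycentric subdivision, and put $\gamma_z=\gamma(g_v(\lfloor z\rfloor))$ and $\gamma'_z=\gamma(g_{v'}(\lfloor z\rfloor))$. Then \eqref{eq:adjacent} and \eqref{eq:apart} hold with $C_1\ell$ replaced by a constant. Let $H(s)\ge s$ be an increasing common modulus of continuity for the finitely many elements of $\Gamma$ of at most this length. Choose $\delta$ satisfying \eqref{eq:small}; it does not depend on $L$. Steps 4 and 5, with $t$ and the obstacles omitted, give maps satisfying (a) and (b) with $r$ independent of $L$. Proposition \ref{prop:BU} yields $2^L=O(L^d)$, which is false for large $L$. \qed

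\section{Proof of Propositions \ref{prop:BU} and \ref{prop:avoid}}\label{sec:props}

\subsection{Proof of Proposition \ref{prop:BU}}
All chains have coefficients in $\mathbb F_2$. Suppose that $2mr|\cK|<2^L$.

\subsubsection*{A balanced subset}
We look for a subset $Z\subset S$ such that, for each coloring in (b), with index $j$, every $j$-line contains an even number of points of $Z$ of each color. These are at most $m|\cK|r2^{(m-1)L}<|S|$ homogeneous linear conditions on $1_Z\in\mathbb F_2^S$. So there is a nonempty solution $Z$.

Fix $v^0\in Z$. For $s\in\mathbb F_2^m$ let
\[
Z_s=\{v\in Z:v_j\ne v^0_j\text{ exactly when }s_j=1\},\qquad\bar s=s+(1,\dots,1).
\]
Let $s^j$ denote $s$ with its $j$-th coordinate changed. The set $Z_s\cup Z_{s^j}$ is the intersection of $Z$ with a union of $j$-lines. Therefore, for each coloring with index $j$,
\begin{equation}\label{eq:parity}
|Z_s\cap E|\equiv|Z_{s^j}\cap E|\pmod2\quad\text{for every color class $E$ of a $j$-line.}
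\end{equation}
Since $Z_0=\{v^0\}$, every $Z_s$ has odd cardinality. All pairs in $Z_s\times Z_{\bar s}$ are transverse.

\subsubsection*{Chains of pairs}
Let $\Delta$ be the diagonal of $M\times M$, and let $\iota$ exchange the two factors. Regard $P_J(v,v')$ as the sum of its simplices of dimension $m-|J|$, and define singular chains in $M\times M$ by
\[
A(s,J)=\sum_{v\in Z_s,\ v'\in Z_{\bar s}}(f_{v,v'},f_{v',v})_*P_J(v,v').
\]
They satisfy
\begin{equation}\label{eq:sym}
\iota A(s,J)=A(\bar s,J),\qquad A(s,J)=A(s^j,J)\ \text{ for }j\in J .
\end{equation}
The first identity is immediate. For the second, note that $P_J(v,v')$ depends only on the $j$-lines of $v$ and $v'$. Fix these two lines and a simplex $\sigma$ of $P_J(v,v')$. By (b), the singular simplex $(f_{v,v'},f_{v',v})|_\sigma$ is constant as $v,v'$ range over color classes $E,E'$ of the two lines. These classes contribute it $|Z_s\cap E|\,|Z_{\bar s}\cap E'|$ times. By \eqref{eq:parity}, the parity of this number is unchanged when $s$ is replaced by $s^j$.

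The $0$-chain $A_0=A(0,\{1,\dots,m\})$ consists of an odd number of points, and it is $\iota$-invariant by \eqref{eq:sym}. So an odd number of its points lie on $\Delta$.

From now on we work in the relative chain complex $C_*=C_*(M\times M,(M\times M)\smallsetminus\Delta)$. The boundary of $P_J(v,v')$ is $\sum_{j\notin J}P_{J\cup\{j\}}(v,v')$ plus a sum of outer simplices. This includes $J=\emptyset$, because the boundary of $\sum_jP_{\{j\}}(v,v')$ consists of outer simplices. By (a),
\[
\partial A(s,J)=\sum_{j\notin J}A(s,J\cup\{j\}).
\]
For $1\le i\le m$, define the $i$-chain
\[
A_i=\sum_{s:\ s_i=\dots=s_m=0}A(s,\{i+1,\dots,m\}).
\]
In $\partial A_i$, the terms with $j<i$ cancel in pairs by \eqref{eq:sym}. What remains is the sum of $A(s,\{i,\dots,m\})$ over the same $s$. For $i\ge2$, the terms with $s_{i-1}=0$ add up to $A_{i-1}$, and by \eqref{eq:sym} those with $s_{i-1}=1$ add up to $\iota A_{i-1}$. Thus
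\begin{equation}\label{eq:ladder}
\partial A_1=A_0,\qquad\partial A_i=(1+\iota)A_{i-1}\quad(2\le i\le m).
\end{equation}

\subsubsection*{The obstruction}
The $\Z/2$-equivariant homology of the pair $(M\times M,(M\times M)\smallsetminus\Delta)$ is computed by the complex $\bigoplus_{i\ge0}w_i\otimes C_*$. Here $w_i$ has degree $i$, $w_{-1}=0$, and
\[
\partial(w_i\otimes A)=w_i\otimes\partial A+w_{i-1}\otimes(1+\iota)A .
\]
By \eqref{eq:ladder}, $\partial\sum_{i=1}^mw_{m-i}\otimes A_i=w_d\otimes A_0$. So $w_d\otimes A_0$ is a boundary.

On the other hand, $\Delta$ has an invariant tubular neighborhood isomorphic to $TM$, with $\iota$ acting by $-1$. In the Borel construction $S^\infty\times_{\Z/2}(M\times M)$ this becomes a vector bundle of rank $d$ over $\R P^\infty\times\Delta$. By excision, its Thom class $U$ is an equivariant cohomology class of degree $d$ of our pair. Over $\R P^\infty\times\{(x,x)\}$ the bundle is the sum of $d$ tautological line bundles, so $U$ restricts there to the nonzero class of degree $d$. Hence $U$ takes the value $1$ on $w_d\otimes(x,x)$ for every $x\in M$. As $A_0$ has an odd number of points on $\Delta$, the class $U$ takes the value $1$ on the boundary $w_d\otimes A_0$. This is a contradiction. \qed

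\subsection{Proof of Proposition \ref{prop:avoid}}
We take $\eps_0\le1$, so we may discard the subspaces at distance more than $1$ from $[0,1]^n$. The remaining ones range over a compact set of affine subspaces. For a cell $e$, let $\cF_e$ consist of all $\Pi\in\cF(q)$ such that $e\subset q+[-1,1]^m$ and $\codim\Pi>\dim e$. It has at most $3^mN'$ elements, and $\cF_e\subset\cF_{e'}$ if $e'$ is a face of $e$.

We construct $\tau$ by induction on $i=\dim e$, so that $\dist(\tau(e),\Pi)\ge c_i>0$ for all $\Pi\in\cF_e$, with $c_i$ depending only on $i,m,n,N'$. Given $\tau|_{\partial e}$, we must choose the value $x\in[0,1]^n$ at the barycenter of $e$. The set $\tau(e)$ is then the cone from $x$ over $\tau(\partial e)$.

By induction, $\tau(\partial e)$ is a union of boundedly many simplices $\sigma$ of dimension less than $i$, each at distance at least $c_{i-1}$ from every $\Pi\in\cF_e$. (There are none if $i=0$.) The cone can meet $\Pi$ only if $x$ lies in $\Pi$ or in the affine hull of some $\sigma\cup\Pi$. These affine subspaces have dimension at most $\dim\Pi+i<n$. So some $x$ gives a cone at positive distance from all $\Pi\in\cF_e$.

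The least of these distances, truncated at $1$, is a continuous function of $x$, of the vertices of $\tau(\partial e)$, and of the subspaces. The permitted configurations of vertices and subspaces form a compact set. Hence the maximum of this function over $x$ is bounded below by some $c_i>0$. Let $x$ be the lexicographically least maximizer.

This proves (1) with $\eps_0=\min_ic_i$. By construction, $\tau|_e$ depends only on the families $\cF_{e'}$ for the faces $e'\subset e$, which gives (2). \qed

\begin{thebibliography}{BRHW}

\bibitem[ABZ]{ABZ} J.~An, A.~Brown and Z.~Zhang, \emph{Zimmer's conjecture for non-split semisimple Lie groups}, arXiv:2411.13858.

\bibitem[BF]{BF} M.~Bestvina and M.~Feighn, \emph{Proper actions of lattices on contractible manifolds}, Invent. Math. \textbf{150} (2002).

\bibitem[BKK]{BKK} M.~Bestvina, M.~Kapovich and B.~Kleiner, \emph{Van Kampen's embedding obstruction for discrete groups}, Invent. Math. \textbf{150} (2002).

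\bibitem[BT]{BT} A.~Borel and J.~Tits, \emph{Groupes r\'eductifs}, Publ. Math. IH\'ES \textbf{27} (1965).

\bibitem[BV]{BV} M.~Bridson and K.~Vogtmann, \emph{Actions of automorphism groups of free groups on homology spheres and acyclic manifolds}, Comment. Math. Helv. \textbf{86} (2011).

\bibitem[BDZ]{BDZ} A.~Brown, D.~Damjanovi\'c and Z.~Zhang, \emph{$C^1$ actions on manifolds by lattices in Lie groups}, Compos. Math. \textbf{158} (2022).

\bibitem[BFH1]{BFH1} A.~Brown, D.~Fisher and S.~Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. \textbf{196} (2022).

\bibitem[BFH2]{BFH2} A.~Brown, D.~Fisher and S.~Hurtado, \emph{Zimmer's conjecture for non-uniform lattices: escape of mass and growth of cocycles}, Geom. Funct. Anal. (2026), arXiv:2105.14541.

\bibitem[BRHW]{BRHW} A.~Brown, F.~Rodriguez Hertz and Z.~Wang, \emph{Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds}, Ann. of Math. \textbf{196} (2022), arXiv:1609.05565.

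\bibitem[BM]{BM} M.~Burger and N.~Monod, \emph{Bounded cohomology of lattices in higher rank Lie groups}, J. Eur. Math. Soc. \textbf{1} (1999).

\bibitem[CE]{CE} J.~Chaika and A.~Eskin, \emph{Every flat surface is Birkhoff and Oseledets generic in almost every direction}, J. Mod. Dyn. \textbf{9} (2015).

\bibitem[CF]{CF} P.~Conner and E.~Floyd, \emph{Differentiable periodic maps}, Springer, 1964.

\bibitem[DH]{DH} B.~Deroin and S.~Hurtado, \emph{Non left-orderability of lattices in higher rank semi-simple Lie groups}, arXiv:2008.10687.

\bibitem[Gh]{Gh} \'E.~Ghys, \emph{Actions de r\'eseaux sur le cercle}, Invent. Math. \textbf{137} (1999).

\bibitem[KM]{KM} D.~Kleinbock and G.~Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. \textbf{138} (1999).

\bibitem[LMR]{LMR} A.~Lubotzky, S.~Mozes and M.~S.~Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES \textbf{91} (2000).

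\bibitem[Mo]{Mo} G.~D.~Mostow, \emph{Strong rigidity of locally symmetric spaces}, Ann. of Math. Studies \textbf{78}, Princeton University Press, 1973.

\bibitem[NZ]{NZ} A.~Nevo and R.~Zimmer, \emph{Homogenous projective factors for actions of semi-simple Lie groups}, Invent. Math. \textbf{138} (1999).

\bibitem[Shi]{Shi} R.~Shi, \emph{Pointwise equidistribution for one parameter diagonalizable group action on homogeneous space}, Trans. Amer. Math. Soc. \textbf{373} (2020).

\bibitem[Ye]{Ye} S.~Ye, \emph{Euler characteristics and actions of automorphism groups of free groups}, Algebr. Geom. Topol. \textbf{18} (2018).

\end{thebibliography}

\end{document}
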